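\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\zz}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}

\title{Every finite poset other than a chain has a $\frac27$--$\frac57$ pair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite poset which is not a chain has two elements $x,y$, such that $x$ precedes $y$ in a uniform random linear extension with probability between $2/7$ and $5/7$. The best previous bounds towards the $\frac13$--$\frac23$ conjecture were $(5-\sqrt5)/10\approx 0.2764$, due to Brightwell, Felsner and Trotter (1995), and its recent improvement by a small absolute constant. We also prove that among infinite thin posets with connected incomparability graph, the Fibonacci poset is the only one with balance constant below $2/7$. The proofs combine the Kahn--Saks inequality, an injective inequality for three-element antichains, and a potential which is monotone along the order of average heights.
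\end{abstract}

\maketitle

\section{Introduction}

\subsection{Foreword}
Inequalities for linear extensions come from several sources, with different strengths. Convex geometry gives log-concavity, and with it control of rare events. Injections are precise about elements which are close to each other in the extension. Chan, Pak and Panova \cite{CPP} made the case for using injections and technical tools side by side.

The best known test for these inequalities is the $\frac13$--$\frac23$ conjecture. It has a peculiar difficulty: it is false for infinite posets. Beyond a certain constant, a proof has to use the fact that the poset begins and ends, and has to carry this information across everything in between, with no loss per step. In this paper we construct a quantity which carries it.

\subsection{Balanced pairs}
Let $P=(X,\prec)$ be a poset with $|X|=n$ elements. A \emph{linear extension} is a bijection $f:X\to[n]$ such that $f(x)<f(y)$ whenever $x\prec y$. Let $f$ be a uniform random linear extension. The \emph{balance constant} of $P$ is
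\[
\delta(P)\,:=\,\max_{x,y\in X}\,\min\big\{\PP[f(x)<f(y)],\ \PP[f(y)<f(x)]\big\}.
\]

\begin{conj}[$\frac13$--$\frac23$ conjecture, \cite{Kis,Fre,Lin}]\label{conj:main}
For every finite poset $P$ which is not a chain, we have $\delta(P)\ge 1/3$.
\end{conj}

The conjecture arose in sorting, where it says that some comparison always rules out a third of the remaining orders. Linial \cite{Lin} proved it for posets of width two; see \cite{Bri99,CP} for other families. Aires \cite{Air} recently proved that $\delta(P)\to1/2$ as the width grows. For general posets, Kahn and Saks \cite{KS} proved that $\delta(P)\ge 3/11\approx0.2727$. This was improved as follows.

\begin{thm}[Brightwell, Felsner and Trotter \cite{BFT}]\label{t:BFT}
For every finite poset $P$ which is not a chain, we have $\delta(P)\ge (5-\sqrt5)/10\approx 0.2764$.
\end{thm}

This bound stood until 2026, when Aires, Chan, Pak and Panova \cite{ACPP} showed that it can be increased by a small absolute constant. Their proof builds on results of Aires and Kahn \cite{AK1,AK2} and of Haqi \cite{Haq}. Our main result raises the bound to $2/7\approx 0.2857$, and says where the pair can be found. Denote by $h(x):=\EE f(x)$ the \emph{average height} of $x$.

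\begin{thm}[Main theorem]\label{t:main}
Let $P$ be a finite poset which is not a chain. List its elements so that $h(x_1)\le\ldots\le h(x_n)$. Then, for some $1\le i<n$, we have:
\[
\frac27\ \le\ \PP\big[f(x_i)<f(x_{i+1})\big]\ \le\ \frac57\,.
\]
In particular, $\delta(P)\ge 2/7$.
\end{thm}

The only outside result used in the proof is the theorem of Kahn and Saks recalled in \S\ref{ss:KS}, and all computations can be checked by hand. Conjecture~\ref{conj:main} remains open, see \S\ref{ss:limits}.

\subsection{Infinite posets}
An infinite poset is \emph{thin} if there is a number $K$ such that every element is incomparable to at most $K$ others. For a thin poset with connected incomparability graph, Brightwell \cite{Bri88} defined the random linear extension as a limit over finite subposets (see Section~\ref{s:inf}). The balance constant is defined as above, with a supremum in place of the maximum.

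The \emph{Fibonacci poset} $\mathcal F$ has elements $x_i$, $i\in\zz$, with $x_i\prec x_j$ if and only if $j\ge i+2$. It satisfies $\delta(\mathcal F)=(5-\sqrt5)/10$. Theorem~\ref{t:BFT} holds for thin posets as well, so it is sharp in that setting \cite{BFT}. We show that this example is unique and isolated.

\begin{thm}\label{t:inf}
Let $P$ be an infinite thin poset with connected incomparability graph. Then either $P$ is isomorphic to $\mathcal F$, or $\delta(P)\ge 2/7$.
\end{thm}

\subsection{Idea of the proof}
The average of the gaps $h(x_{i+1})-h(x_i)$ is at most one. Kahn and Saks study one small gap, while Brightwell, Felsner and Trotter study two consecutive gaps with a small sum. We keep account of all gaps at once.

Suppose no consecutive pair is balanced. If $x_{i-1}$ and $x_{i+1}$ are incomparable, we show that the two gaps at $x_i$ add up to definitely more than two. The remaining indices form intervals along which $x_{i-1}\prec x_{i+1}$. There the gaps can be less than one. However, up to explicit boundary terms, the total deficit of such an interval is at most $1/7$, \emph{whatever its length}. The surpluses pay for the deficits, and this gives a contradiction.

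\subsection{Structure of the paper}
Section~\ref{s:not} fixes the notation. We prove inequalities for pairs of elements in Section~\ref{s:pairs}, and for triples in Section~\ref{s:triples}. In Section~\ref{s:pot} we define the potential and prove Theorem~\ref{t:main}. Theorem~\ref{t:inf} is proved in Section~\ref{s:inf}. Section~\ref{s:fin} has final remarks.

\section{Basic definitions and notation}\label{s:not}

We write $x\parallel y$ for distinct incomparable elements, and $t_+:=\max\{t,0\}$. The \emph{dual poset} is obtained by reversing all relations.

We identify a linear extension $f$ with the word $f^{-1}(1)\cdots f^{-1}(n)$, and write $x<y$ for the event that $x$ precedes $y$ in this word. A \emph{factor} is a block of consecutive letters. Exchanging two adjacent incomparable letters gives another linear extension. We often use the following observation and its dual: if $x\parallel y$, $x\prec u$, and $u$ precedes $y$ in some linear extension, then $u\parallel y$.

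For an ordered pair $(x,y)$ of distinct elements, define
\begin{equation}\label{eq:def}
\De=\De(x,y):=f(y)-f(x),\qquad p:=\PP[y<x],\qquad s:=\EE\De-1,\qquad \si:=\tfrac27-p.
\end{equation}
We call $s$ the \emph{surplus} of the pair. For a triple $(x,y,z)$, unprimed symbols refer to $(x,y)$ and primed symbols refer to $(y,z)$. Finally, define the \emph{truncation} $\psi:\zz\to\mathbb R$ and the \emph{truncation loss} $L$ of a pair by
\[
\psi(k):=\begin{cases}-3&\text{if }k\le-3,\\ \ k&\text{if }|k|\le3,\\ 7/2&\text{if }k\ge4,\end{cases}
\qquad\qquad L:=\big(\EE\psi(\De)-\EE\De\big)_+\,.
\]

\section{Inequalities for pairs}\label{s:pairs}

Throughout this section $x\parallel y$. For $k\ge1$, let $a_k:=\PP[\De=k]$ and $b_k:=\PP[\De=-k]$.

\subsection{The Kahn--Saks inequality}\label{ss:KS}
The log-concavity in the next theorem extends Stanley's inequality \cite{Sta}, and is a consequence of the Alexandrov--Fenchel inequality.

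\begin{thm}[Kahn and Saks \cite{KS}]\label{t:KS}
We have $a_1=b_1>0$ and $a_2+b_2\le a_1+b_1$. Each of the sequences $(a_k)$ and $(b_k)$ is log-concave, and its positive terms form an initial segment.
\end{thm}

The next lemma is a convenient form of the comparison with geometric sequences made in \cite{KS}. Let
\[
\ve:=\frac{b_1}{p}\in(0,1],\qquad \rho:=\Big(1-\frac{b_2}{b_1}\Big)_+,\qquad F_m(\ve):=\frac{(1+\ve)^m}{\ve}\,.
\]

\begin{lemma}
We have $\rho\le\ve$. For all integers $j\ge0$ and $m\ge3$, we have:
\begin{align}
\textstyle\sum_k (k-j)_+\,b_k\ &\le\ p\,(1-\ve)^j/\ve,\label{eq:tail}\\
\PP[\De\ge4]\ &\ge\ 1-p\,(1+\ve)^3,\label{eq:four}\\
\EE\De\ &\ge\ m-p\,F_m(\ve)+\tbinom m3(\ve-\rho)\,b_1.\label{eq:Fm}
\end{align}
\end{lemma}

\begin{proof}
Let $r_k:=b_k+b_{k+1}+\ldots$ By log-concavity, the ratio $r_k/b_k$ is weakly decreasing as long as $b_k>0$. Hence $b_k\ge\ve r_k$ for all $k$, and so $r_k\le p(1-\ve)^{k-1}$. Summing over $k>j$ gives \eqref{eq:tail}. Also, $b_2\ge\ve(p-b_1)=(1-\ve)b_1$, so $\rho\le\ve$.

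Next, $a_2\le2b_1-b_2\le(1+\rho)a_1$. Log-concavity gives $a_k\le b_1(1+\rho)^{k-1}\le \ve p(1+\ve)^{k-1}$, which implies \eqref{eq:four}. It also gives
\[
\sum_k k\,a_k\ \ge\ m(1-p)-\sum_{k<m}(m-k)\,a_k\ \ge\ m(1-p)-b_1\sum_{j=2}^m\binom mj\rho^{j-2}.
\]
Use $\rho\le\ve$ in all terms with $j\neq3$, and subtract $\sum_k kb_k\le p/\ve$. This proves \eqref{eq:Fm}.
\end{proof}

\subsection{A remainder term}
Kahn and Saks also proved that $a_2\le a_1+a_3$. We need to keep track of the image of the injection behind this inequality.

\begin{lemma}\label{l:rem}
Let $\zeta:=0$, or let $\zeta:=\EE\big(\De(v,y)-1\big)_+$ for some element $v\succ x$. Then:
\begin{equation}\label{eq:rem}
\EE\De\ \ge\ \frac52-p\Big(\frac52+2\ve+\frac1\ve\Big)+\frac\zeta2\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the event that the word has a factor $xuwy$ with $u\parallel x$. Take a word with a factor $xwy$. If $w\parallel x$, replace this factor with $wxy$. Otherwise $x\prec w$, so $w\parallel y$. In this case, if $x$ is immediately preceded by a letter $u\parallel x$, replace $uxwy$ with $xuwy$; if not, replace $xwy$ with $xyw$. Each of the three operations is injective. The first and the third have disjoint images, as one sees from the letter before $x$. Thus $a_2\le a_1+\PP[G]$.

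Let $Z:=0$ or $Z:=(\De(v,y)-1)_+$, respectively. We have $Z\le(\De-2)_+$. On $G$ we have $Z=0$, since $v$ follows $x$ and $v\ne u$. Therefore $2\De-5\ge \De-2\ge Z+\mathbf 1_G$ whenever $\De\ge3$, and
\[
\sum_k(2k-5)\,a_k\ \ge\ -3a_1-a_2+\zeta+\PP[G]\ \ge\ \zeta-4a_1 .
\]
In other words, $\sum_k ka_k\ge\frac52(1-p)-2\ve p+\frac\zeta2$. Now subtract $\sum_k kb_k\le p/\ve$.
\end{proof}

\subsection{Unbalanced pairs}
Let $T:=\sum_k(k-1)b_k$ be the expected number of letters which come after $y$ and before $x$.

\begin{prop}\label{p:pair}
Let $x\parallel y$ and $p\le 2/7$. Then:
\begin{enumerate}
\item[(a)] $s-\si\ge-\frac1{14}$\,;
\item[(b)] either $s-\si\ge\frac27$, or both $L\le\frac1{14}$ and $s-\si-L\ge-\frac1{14}$\,;
\item[(c)] if $T>\frac1{14}$, then $s-2\si\ge\min\big\{\zeta,\frac1{14}\big\}-\frac1{14}$, for every $\zeta$ as in Lemma~\ref{l:rem}.
\end{enumerate}
\end{prop}

\begin{proof}
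All functions of $\ve$ bounded below are convex on $(0,1]$, so it suffices to check the upper bounds on them at the endpoints of each interval. By \eqref{eq:tail} with $j=3$, we have:
\begin{equation}\label{eq:L}
\EE\psi(\De)-\EE\De\ \le\ p\,\frac{(1-\ve)^3}{\ve}-\frac12\,\PP[\De\ge4].
\end{equation}
For $\ve\ge\frac12$, this gives $L\le p/4\le\frac1{14}$. For $0.36\le\ve\le\frac12$, we have $(1-\ve)^3/\ve+\frac12(1+\ve)^3\le2$, the values at the endpoints being $1.985\ldots$ and $1.9375$. By \eqref{eq:four}, the right side of \eqref{eq:L} is then at most $2p-\frac12\le\frac1{14}$. Thus $L\le\frac1{14}$ for all $\ve\ge0.36$. We now bound the surplus in three ranges.

\smallskip
\emph{Case $\ve\le0.36$.} First suppose $\frac1{k+1}\le\ve\le\frac1k$ for an integer $k\ge4$. The function $F_{k+2}$ is increasing on this interval, so
\[
F_{k+2}(\ve)\ \le\ (k+1)\big(1+\tfrac1k\big)^{k+1}\ \le\ (k+1)\big(\tfrac54\big)^5\ \le\ 3.1\,(k+1).
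\]
Since $3.1\,p<1$, inequality \eqref{eq:Fm} gives
\begin{equation}\label{eq:small}
\EE\De\ \ge\ 1+(k+1)(1-3.1\,p)\ \ge\ 6-15.5\,p\ =\ \tfrac{11}7+15.5\,\si\qquad\text{for all }\ \ve\le\tfrac14\,.
\end{equation}
For $\frac14\le\ve\le0.36$, we have $F_5(\ve)\le F_5(0.36)<13$, so $s\ge4-13p=\frac27+13\si$. In both subcases, $s\ge\frac27+2\si$.

\smallskip
\emph{Case $0.36\le\ve\le\frac23$.} Here $F_3(\ve)\le7$, the values at the endpoints being $6.98\ldots$ and $6.94\ldots$ Thus $s\ge2-7p=7\si$.

\smallskip
\emph{Case $\ve\ge\frac23$.} Here $2\ve+1/\ve+(1-\ve)^3/\ve\le3$. By \eqref{eq:rem} with $\zeta=0$ and by \eqref{eq:L}, we get $s-L\ge\frac32-\frac{11}2p=-\frac1{14}+\frac{11}2\si$.

\smallskip
This proves (b), and (a) follows. It also proves (c) when $\ve\le\frac23$, since then $s\ge2\si$. Finally, suppose $T>\frac1{14}$ and $\ve\ge\frac23$. By \eqref{eq:tail} with $j=1$, we have $(1-\ve)/\ve>\frac14$, so $\ve<\frac45$. On $[\frac23,\frac45]$ we have $2\ve+1/\ve\le\frac{23}8$, and \eqref{eq:rem} gives
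\[
s\ \ge\ \tfrac32-\tfrac{43}8\,p+\tfrac12\zeta\ =\ \tfrac{43}8\,\si+\tfrac12\big(\zeta-\tfrac1{14}\big).
\]
Since $t/2\ge\min\{t,0\}$ for all real $t$, this implies (c).
\end{proof}

\section{Inequalities for triples}\label{s:triples}

\subsection{The antichain inequality}
The next result holds with no assumption on the balance constant. Its proof uses only local moves of letters.

\begin{thm}\label{t:anti}
Let $\{x,y,z\}$ be a three-element antichain in a finite poset. Then:
\begin{equation}\label{eq:anti}
\EE\psi(\De)+\EE\psi(\De')+\tfrac{13}2\,(p+p')\ \ge\ 6.
\end{equation}
\end{thm}

\begin{proof}
Let $\varphi(k):=2\psi(k)+13\cdot\mathbf 1_{k<0}-6$. Explicitly:
\[
\begin{array}{c|ccccccc}
k&\le-3&-2&-1&1&2&3&\ge4\\ \hline
\varphi(k)&1&3&5&-4&-2&0&1
\end{array}
\]
We need to show that the sum of $\varphi(\De)+\varphi(\De')$ over all linear extensions is nonnegative.

Deleting $x,y,z$ from a linear extension leaves a word with $n-2$ \emph{slots}: before the first letter, between the letters, and after the last letter. A \emph{placement} consists of this word and the slots occupied by $x$, $y$ and $z$. Elements in the same slot can appear in any order, and we enclose them in braces. Thus a placement represents $1$, $2$ or $6$ linear extensions. Its \emph{score} is the sum of $\varphi(\De)+\varphi(\De')$ over these extensions.

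A placement has \emph{type} $(i,j)$ if $y$ is $i$ slots to the right of $x$, and $z$ is $j$ slots to the right of $y$, where $i,j\in\zz$. The score $S(i,j)$ depends only on the type. Passing to the dual poset and exchanging the names of $x$ and $z$ turns type $(i,j)$ into type $(j,i)$, and $S(i,j)=S(j,i)$. Directly from the definition:
\[
\begin{array}{c|cccccc}
j&\le-2&-1&0&1&2&\ge3\\ \hline
S(0,j)&3&5&6&-1&2&3\\
S(1,j)&-1&2&-1&-4&-2&-1
\end{array}
\qquad\text{and}\qquad S(i,-1)=4\ \text{ for }\ i\ge2.
\]
If $i,j\notin\{0,1\}$, then $\De,\De'\notin\{1,2\}$, so $S(i,j)\ge0$. Hence the negative types are $(1,j)$ and $(j,1)$ with $j\ne-1$. We charge the deficit of each negative placement to another placement, and check that no placement is charged more than its score. In each rule, the letters which are not displayed stay in place.

\smallskip
\emph{Rule 1: types $(1,j)$ with $|j|\ge2$.} There is a factor $xuy$. If $u\parallel x$, replace it with $u\{xy\}$, which gives type $(0,j)$. Otherwise $u\parallel y$, and we replace it with $\{xy\}u$, which gives type $(0,j+1)$. Both operations are injective. Thus a placement of type $(0,3)$ is charged at most $1+2=3$, a placement of any other type $(0,j)$ is charged at most $2$, and types $(0,0)$, $(0,1)$ are not charged. These charges are within the scores. For types $(j,1)$ with $|j|\ge2$, use the dual rule.

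\smallskip
\emph{Rule 2: type $(1,0)$.} There is a factor $xu\{yz\}$. If $u\parallel x$, replace it with $u\{xyz\}$. Otherwise $u\parallel z$, and we replace it with $\{xz\}uy$. For type $(0,1)$, use the dual rule. In total, a placement of type $(1,-1)$ or $(-1,1)$ is charged at most $1$, and a placement of type $(0,0)$ is charged at most $2$.

\smallskip
\emph{Rule 3: type $(1,1)$.} The deficit is $4$. Every placement of type $(0,0)$, $(2,-1)$, $(-1,2)$ or $(-1,3)$ still has at least $4$ available, so it suffices to give an injection into placements of these types. There is a factor $xuyvz$. Call $x$ \emph{mobile} if the letter $t$ immediately before this factor exists and $t\parallel x$. Call $z$ \emph{mobile} if the letter $w$ immediately after it exists and $w\parallel z$. Define the map as follows:
\[
\begin{array}{cllcl}
(1)& x\parallel u,\ v\parallel z & & xuyvz\ \mapsto\ u\{xyz\}v & \text{type }(0,0)\\[2pt]
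(2)& x\prec u,\ v\parallel z,& x\text{ not mobile} & xuyvz\ \mapsto\ \{xyz\}uv & \text{type }(0,0)\\
(3)& x\prec u,\ v\parallel z,& x\text{ mobile} & txuyvz\ \mapsto\ xtzuyv & \text{type }(2,-1)\\[2pt]
(4)& x\parallel u,\ v\prec z,& z\text{ not mobile} & xuyvz\ \mapsto\ uv\{xyz\} & \text{type }(0,0)\\
(5)& x\parallel u,\ v\prec z,& z\text{ mobile} & xuyvzw\ \mapsto\ uyvxwz & \text{type }(-1,2)\\[2pt]
(6)& x\prec u,\ v\prec z,& z\text{ not mobile} & xuyvz\ \mapsto\ xvzuy & \text{type }(2,-1)\\
(7)& x\prec u,\ v\prec z,& z\text{ mobile} & xuyvzw\ \mapsto\ yvxuwz & \text{type }(-1,3)
\end{array}
\]
If $x\prec u$, then $u\parallel y$ and $u\parallel z$. If $v\prec z$, then $v\parallel x$ and $v\parallel y$. If both relations hold, then $u\parallel v$, since $x\parallel z$. Thus every line changes the order of incomparable letters only, and produces a valid placement.

Each line is injective, so it remains to separate the images of equal type. In (2), the block $\{xyz\}$ is not immediately preceded by a letter incomparable to $x$, while in (1) and (4) it is. In (4), the block is not immediately followed by a letter incomparable to $z$, while in (1) it is. Finally, $y$ is immediately followed by a letter incomparable to $z$ in (3), but not in (6). This completes the proof.
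\end{proof}

\begin{ex}\label{ex:sharp}
Let $P$ have five elements, with cover relations $u\prec y$, $u\prec z$, $x\prec v$ and $y\prec v$. There are four placements, of types $(0,0)$, $(1,0)$, $(0,1)$ and $(1,1)$. The total score is $6-1-1-4=0$, so \eqref{eq:anti} is an equality.
\end{ex}

\begin{cor}\label{c:anti}
Let $\{x,y,z\}$ be an antichain with $p,p'\le2/7$. Let $\bar s:=s-\si$ and $\bar s':=s'-\si'$. Then each of the numbers $\bar s+\bar s'$, \ $2\bar s+\bar s'$ and $\bar s+2\bar s'$ is at least $1/7$.
\end{cor}

\begin{proof}
If $\bar s\ge\frac27$ or $\bar s'\ge\frac27$, the claim follows from Proposition~\ref{p:pair}(a). Otherwise, the second alternative of Proposition~\ref{p:pair}(b) holds for both pairs. By \eqref{eq:anti}, we have
\[
s+s'\ \ge\ 4-\tfrac{13}2(p+p')-L-L'\ =\ \tfrac27+\tfrac{13}2(\si+\si')-L-L'.
\]
Hence $\bar s+\bar s'\ge\frac27-L-L'\ge\frac17$, and $2\bar s+\bar s'\ge\frac27-L'+(\bar s-L)\ge\frac17$. The last inequality is symmetric.
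\end{proof}

\subsection{Triples with one relation}

\begin{lemma}\label{l:one}
Let $x\parallel y$, $x\parallel z$ and $y\prec z$, and suppose $p\le2/7$. Let $\gamma:=(1+2\rho)\,b_1$, where $\rho$ and $b_1$ refer to the pair $(x,y)$. Then:
\begin{equation}\label{eq:one}
s+\gamma\ \ge\ \tfrac5{14}+\si,\qquad s+2\gamma\ \ge\ \tfrac47,\qquad s'\ \ge\ \gamma.
\end{equation}
Moreover, let $v\succ y$, $v\ne z$, and let $\kappa$ be the expected number of letters other than $x$ which come after $v$ and before $z$. Then $s'\ge\gamma+\kappa$.
\end{lemma}

\begin{proof}
Let $N$ be the number of letters other than $x$ between $y$ and $z$. Then $s'=\PP[y<x<z]+\EE N$, and the first term is at least $b_1$. The factor $yxz$ has probability at most $b_2$, since $x$ and $z$ can be exchanged. Thus, with probability at least $(b_1-b_2)_+=\rho b_1$, there is a factor $yx$ which is not immediately followed by $z$. These words have $N\ge1$, and so do the words obtained from them by exchanging $x$ and $y$. Hence $\PP[N\ge1]\ge2\rho b_1$, and $s'\ge\gamma$. If $v<z$, then $N$ counts $v$ and all letters counted by $\kappa$. Thus $\EE N\ge\PP[N\ge1]+\kappa$, which gives the last claim.

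It remains to prove that $\EE\De+\gamma\ge\frac{19}{14}+\si$ and $\EE\De+2\gamma\ge\frac{11}7$. For $\ve\le\frac14$, both follow from \eqref{eq:small}. For $m\ge4$ and $c\in\{1,2\}$, we have $\binom m3\ge2c$, so \eqref{eq:Fm} gives
\[
\EE\De+c\gamma\ \ge\ m-p\,H(\ve),\qquad\text{where}\quad H(\ve):=F_m(\ve)-c\,\ve(1+2\ve).
\]
The function $H$ is a Laurent polynomial with nonnegative coefficients, so it is convex. We use it in four cases:
\[
\begin{array}{cc|c|c|c|c}
c&m&\text{range of }\ve&H\text{ at the endpoints}&\text{bound }M\text{ on }H&m-\frac27M\\ \hline
1&5&[1/4,\,1/3]&11.83\ldots,\ \ 12.08\ldots&51/4&19/14\\
1&4&[1/3,\,1/2]&8.92\ldots,\ \ 9.125&37/4&19/14\\
2&5&[1/4,\,1/3]&11.45\ldots,\ \ 11.53\ldots&12&11/7\\
2&4&[1/3,\,2/3]&8.37\ldots,\ \ 8.46\ldots&17/2&11/7
\end{array}
\]
Since $m-pM=m-\frac27M+M\si$, this proves the first inequality for $\ve\le\frac12$, and the second for $\ve\le\frac23$.

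Now let $\ve\ge\frac12$. We have $\sum_k ka_k\ge3(1-p)-2a_1-a_2\ge 3(1-p)-4b_1+b_2$, and
\[
\textstyle\sum_k kb_k\,=\,3p-2b_1-b_2+\sum_k(k-3)_+\,b_k\,,\qquad \gamma\,\ge\,3b_1-2b_2\,.
\]
Together with \eqref{eq:tail}, these give
\[
\textstyle\EE\De+\gamma\ \ge\ 3-6p+b_1-\sum_k(k-3)_+\,b_k\ \ge\ 3-6p+\frac p2-\frac p4\ =\ \frac{19}{14}+\frac{23}4\,\si.
\]
If $\ve\ge\frac23$, then also $\gamma\ge3b_1-2(p-b_1)\ge p$. Therefore $\EE\De+2\gamma\ge\frac{19}{14}+\si+p=\frac{23}{14}>\frac{11}7$.
\end{proof}

\section{Proof of the main theorem}\label{s:pot}

\subsection{The potential}
Suppose that $P$ is a counterexample to Theorem~\ref{t:main}. Add a two-element chain below $P$ and a two-element chain above $P$. The result is again a counterexample, and we denote its elements by $x_1,\ldots,x_n$, in the order of average heights. This order is a linear extension.

Let $p_i$, $s_i$ and $\si_i$ be the quantities \eqref{eq:def} for the pair $(x_i,x_{i+1})$. If $p_i>\frac57$, then Proposition~\ref{p:pair}(a) applied to $(x_{i+1},x_i)$ gives $h(x_i)>h(x_{i+1})$, which is false. Therefore,
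\[
\si_i\,=\,\tfrac27-p_i\,>\,0\qquad\text{for all }\ i.
\]
An index $1<i<n$ is \emph{closed} if $x_{i-1}\prec x_{i+1}$, and \emph{open} otherwise. The indices $2$ and $n-1$ are closed. Let
\begin{equation}\label{eq:d}
d_i\,:=\,\sum_{\ell>i}\PP[x_\ell<x_i]-\sum_{\ell<i}\PP[x_i<x_\ell],\qquad D_i\,:=\,d_i-p_i+p_{i-1}\,=\,d_i+\si_i-\si_{i-1}\,.
\end{equation}
Note that $d_i=h(x_i)-i$, so $d_{i+1}-d_i=s_i$. We split the terms of $D_i$ into four groups:
\begin{align*}
A_i&:=\sum_{\ell>i+1}\PP[x_\ell<x_i\text{ and }x_\ell<x_{i+1}],&
U_i&:=\sum_{\ell>i+1}\PP[x_{i+1}<x_\ell<x_i],\\
B_i&:=\sum_{\ell<i-1}\PP[x_i<x_\ell\text{ and }x_{i-1}<x_\ell],&
V_i&:=\sum_{\ell<i-1}\PP[x_i<x_\ell<x_{i-1}].
\end{align*}
Then $D_i=A_i+U_i-B_i-V_i$. Define the \emph{lower} and the \emph{upper potential} by
\[
\Phi_i^-:=D_i-\alpha_i\,,\qquad \Phi_i^+:=D_i+\beta_i\,,\qquad\text{where}\quad \alpha_i:=\min\big\{U_i,\tfrac1{14}\big\},\quad \beta_i:=\min\big\{V_i,\tfrac1{14}\big\}.
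\]

\subsection{Closed indices}

\begin{lemma}\label{l:step}
Suppose that $i$ and $i+1$ are closed. Then:
\begin{enumerate}
\item[(a)] $A_{i+1}-B_{i+1}\ge A_i-B_i$\,;
\item[(b)] if $U_i>\frac1{14}$, then $\Phi^-_{i+1}\ge\Phi^-_i+\si_{i-1}+\si_{i+1}$\,;
\item[(c)] if $V_{i+1}>\frac1{14}$, then $\Phi^+_{i+1}\ge\Phi^+_i+\si_{i-1}+\si_{i+1}$\,.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell>i+1$, and suppose that $x_\ell$ precedes both $x_i$ and $x_{i+1}$. Since $x_i\prec x_{i+2}$, we have $\ell>i+2$, and $x_\ell$ precedes both $x_{i+1}$ and $x_{i+2}$. Hence $A_{i+1}\ge A_i$. Dually, the relation $x_{i-1}\prec x_{i+1}$ gives $B_i\ge B_{i+1}$. This proves (a).

By \eqref{eq:d}, we have $D_{i+1}-D_i=s_i-2\si_i+\si_{i-1}+\si_{i+1}$. If $U_i>\frac1{14}$, then $x_i\parallel x_{i+1}$. Apply Proposition~\ref{p:pair}(c) to this pair, with $v=x_{i+2}$. Here $T\ge U_i$ and $\zeta\ge U_{i+1}$, so $s_i-2\si_i\ge\alpha_{i+1}-\frac1{14}=\alpha_{i+1}-\alpha_i$. This proves (b). For (c), apply the same proposition to the pair $(x_{i+1},x_i)$ in the dual poset, with $v=x_{i-1}$. It gives $s_i-2\si_i\ge\beta_i-\beta_{i+1}$.
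\end{proof}

\begin{lemma}\label{l:closed}
Let $i\le j$, and suppose that all indices $i,\ldots,j$ are closed. Then $\Phi_j^+\ge\Phi_i^-$.
\end{lemma}

\begin{proof}
Let $k$ be the smallest index with $i\le k<j$ and $U_k\le\frac1{14}$; if there is none, let $k:=j$. Let $\ell$ be the largest index with $k<\ell\le j$ and $V_\ell\le\frac1{14}$; if there is none, let $\ell:=k$. Parts (b) and (c) of Lemma~\ref{l:step} give $\Phi^-_i\le\Phi^-_k$ and $\Phi^+_\ell\le\Phi^+_j$. It remains to show that $\Phi_k^-\le\Phi_\ell^+$. This is clear for $k=\ell$. For $k<\ell$, we have $\alpha_k=U_k$ and $\beta_\ell=V_\ell$, so part (a) gives
\[
\Phi_k^-\,=\,A_k-B_k-V_k\ \le\ A_\ell-B_\ell+U_\ell\,=\,\Phi^+_\ell\,.\qedhere
\]
\end{proof}

\subsection{Open indices}

\begin{lemma}\label{l:open}
Let $i$ and $j\ge i+2$ be closed indices, and suppose that all indices between them are open. Then $\Phi_j^-\ge\Phi_i^++\si_{i-1}+\si_j$.
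\end{lemma}

\begin{proof}
For $i<k<j$, define
\[
\lambda_k:=\begin{cases}s_{k-1}-\si_{k-1}-\beta_i&\text{if }k=i+1,\\ s_{k-1}/2&\text{otherwise,}\end{cases}
\qquad
\mu_k:=\begin{cases}s_k-\si_k-\alpha_j&\text{if }k=j-1,\\ s_k/2&\text{otherwise.}\end{cases}
\]
By \eqref{eq:d}, we have:
\[
\Phi_j^--\Phi_i^+\ =\ \si_{i-1}+\si_j+\sum_{i<k<j}(\lambda_k+\mu_k).
\]
We show that $\lambda_k+\mu_k\ge0$ for every $k$. Let $(x,y,z):=(x_{k-1},x_k,x_{k+1})$. Since $x\parallel z$, at most one of the relations $x\prec y$ and $y\prec z$ holds.

Suppose that neither holds. In the notation of Corollary~\ref{c:anti}, we have $\lambda_k\ge\bar s-\frac1{14}$ or $\lambda_k\ge\bar s/2$. Similarly, $\mu_k\ge\bar s'-\frac1{14}$ or $\mu_k\ge\bar s'/2$. In all four cases the sum is nonnegative by that corollary.

Suppose that $y\prec z$, and use Lemma~\ref{l:one}. If $k<j-1$, then $\mu_k\ge\gamma/2$. If $k=j-1$, then $v:=x_{j+1}$ satisfies $v\succ y$, because $j$ is closed. For this $v$ we have $\kappa\ge U_j\ge\alpha_j$. Since $\si_k=\frac27$, we get $\mu_k\ge\gamma-\frac27$. On the other side, $\lambda_k\ge s-\si-\frac1{14}$ or $\lambda_k=s/2$. By \eqref{eq:one} and Proposition~\ref{p:pair}(a), all four sums are nonnegative:
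\begin{gather*}
\big(s-\si-\tfrac1{14}\big)+\big(\gamma-\tfrac27\big)\ge0,\qquad
\tfrac s2+\big(\gamma-\tfrac27\big)\ge0,\qquad
\tfrac s2+\tfrac\gamma2\ge0,\\
\big(s-\si-\tfrac1{14}\big)+\tfrac\gamma2\ =\ \tfrac12(s-\si+\gamma)+\tfrac12(s-\si)-\tfrac1{14}\ \ge\ \tfrac5{28}-\tfrac1{28}-\tfrac2{28}\ >\ 0.
\end{gather*}
The case $x\prec y$ is dual.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
The added elements have fixed positions, so $\Phi_2^-=\Phi^+_{n-1}=0$. Let $[i_1,j_1],\ldots,[i_r,j_r]$ be the maximal intervals of closed indices, from left to right. Then $i_1=2$ and $j_r=n-1$. If $r\ge2$, then Lemmas~\ref{l:closed} and~\ref{l:open} give a contradiction:
\[
0\,=\,\Phi^-_{i_1}\,\le\,\Phi^+_{j_1}\,<\,\Phi^-_{i_2}\,\le\,\Phi^+_{j_2}\,\le\,\ldots\,\le\,\Phi^+_{j_r}\,=\,0.
\]
Thus all indices are closed. The elements with even indices form a chain, and so do the elements with odd indices. We finish as in Linial's proof for width two \cite{Lin}.

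Let $i$ be the smallest index with $x_i\parallel x_{i+1}$, so that $x_1\prec\ldots\prec x_i$. If $x_i<x_\ell<x_{i+1}$, then $\ell>i$ and $\ell\equiv i \pmod 2$, which implies $x_{i+2}<x_{i+1}$. On the other hand, the factors $x_ix_{i+1}$ and $x_{i+1}x_i$ have the same probability, which is at most $p_i$. Therefore $1-p_i\le p_{i+1}+p_i$. This is impossible for $p_i,p_{i+1}<\frac27$. \qed

\section{Infinite posets}\label{s:inf}

\subsection{Passing to the limit}
Let $P$ be as in Theorem~\ref{t:inf}, with every element incomparable to at most $K$ others. Then $P$ is countable. Its intervals are finite: if $x\prec w\prec y$, then $w$ is incomparable to some vertex of a fixed path from $x$ to $y$ in the incomparability graph.

Exhaust $P$ by finite convex subposets $Q_1\subset Q_2\subset\ldots$ By \cite{Bri88} (see also \cite{BFT}), for every finite set of elements, the law of its relative order in a uniform linear extension of $Q_N$ converges as $N\to\infty$. The limit does not depend on the exhaustion, and defines the random linear extension of $P$.

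Only finitely many elements can appear between two given elements $x,y$. Hence their signed distance $\De(x,y)$ is well defined, and all probabilities and expectations in Sections~\ref{s:pairs} and~\ref{s:triples} are limits of their values in $Q_N$. In particular, Proposition~\ref{p:pair}, Corollary~\ref{c:anti} and Lemma~\ref{l:one} hold for $P$, provided that $p$ and $p'$ are strictly less than $2/7$.

Suppose now that $c:=\frac27-\delta(P)>0$. Define $h$ up to an additive constant by $h(y)-h(x)=\EE\De(x,y)$. By Proposition~\ref{p:pair}(a), any two heights differ by at least $\frac{13}{14}$. Thus the elements can be indexed by an interval of $\zz$, in the order of heights. If this interval has a first or a last index, add an infinite chain below or above $P$. We obtain elements $x_i$, $i\in\zz$, with $\si_i\ge c$ for all $i$.

Define $d_i$ by \eqref{eq:d}. Then $|d_i|\le K$, so the potentials $\Phi_i^\pm$ are bounded. We still have $d_{i+1}-d_i=s_i$, as one sees by restricting the random order to a large finite interval of indices. Therefore Lemmas~\ref{l:step}--\ref{l:open} hold with the same proofs.

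\begin{lemma}\label{l:allclosed}
If $\delta(P)<2/7$, then all indices are closed.
\end{lemma}

\begin{proof}
For every open index $k$ we have $s_{k-1}+s_k\ge\frac17$, by Corollary~\ref{c:anti} and Lemma~\ref{l:one}. Since $d_i$ is bounded, every maximal interval of open indices is finite. By Lemmas~\ref{l:closed} and~\ref{l:open}, each such interval raises the potential by at least $2c$. Thus there are finitely many open indices. Suppose there is at least one. Let $i+1$ be the first and $j-1$ the last of them. Then $\Phi_j^->\Phi_i^+$.

For $k\ge j$, every $x_\ell$ with $\ell>k+1$ is above $x_k$ or $x_{k+1}$ in the poset, so $A_k=0$. By Lemma~\ref{l:step}(b) and boundedness, there is a smallest $k\ge j$ with $U_k\le\frac1{14}$, and
\[
\Phi_j^-\ \le\ \Phi_k^-\ =\ -B_k-V_k\ \le\ 0.
\]
Dually, $\Phi_i^+\ge0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:inf}}
We use the \emph{Graham--Yao--Yao inequality} \cite{GYY}: if a finite poset is partitioned into chains $C$ and $C'$, then the events $u<u'$ and $v<v'$ are nonnegatively correlated, for all $u,v\in C$ and $u',v'\in C'$.

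Suppose $\delta(P)<\frac27$. By Lemma~\ref{l:allclosed}, the even and the odd elements form two chains. Let $x_i\parallel x_{i+1}$. Consider the events $x_i<x_{i-1}$ and $x_{i+2}<x_{i+1}$, and let $W_i$ be their intersection. Each of the two events implies $x_i<x_{i+1}$. Apply the Graham--Yao--Yao inequality to $Q_N$ with the relation $x_i\prec x_{i+1}$ added, and take the limit. We obtain:
\begin{equation}\label{eq:GYY}
\PP[W_i]\ \ge\ \frac{p_{i-1}\,p_{i+1}}{1-p_i}\,.
\end{equation}
The factor $x_ix_{i+1}$ appears if and only if $x_i<x_{i+1}$ and neither of the two events occurs. Thus, for the pair $(x_i,x_{i+1})$, we have:
\[
b_1\,=\,1-p_i-p_{i-1}-p_{i+1}+\PP[W_i]\ \ge\ (1-p_i)\Big(1-\frac{p_{i-1}}{1-p_i}\Big)\Big(1-\frac{p_{i+1}}{1-p_i}\Big)\ \ge\ \tfrac75\big(\tfrac57-p_{i-1}\big)\big(\tfrac57-p_{i+1}\big).
\]
Both of the last two factors are at least $\frac37$, and $b_1\le\frac27$. Hence $p_{i-1},p_{i+1}\ge\frac5{21}$. By induction in both directions, all consecutive pairs are incomparable, and $p_i\ge\frac5{21}$ for all $i$. In particular, no chains were added to $P$. We also get $b_1\ge\frac9{35}$, so
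\begin{equation}\label{eq:35}
\PP\big[\De(x_i,x_{i+1})\le-2\big]\ \le\ \tfrac27-\tfrac9{35}\ =\ \tfrac1{35}\qquad\text{for all }\ i.
\end{equation}

Suppose that $x_{i-1}\parallel x_{i+2}$ for some $i$. On $W_i$, either $x_{i+2}<x_{i-1}$, or $x_i<x_{i-1}<x_{i+2}<x_{i+1}$. In the second case, no element of either chain can lie between $x_{i-1}$ and $x_{i+2}$, so these two letters can be exchanged. By \eqref{eq:GYY}, it follows that
\[
\PP[x_{i+2}<x_{i-1}]\ \ge\ \tfrac12\,\PP[W_i]\ \ge\ \tfrac12\cdot\big(\tfrac5{21}\big)^2\cdot\tfrac{21}{16}\ =\ \tfrac{25}{672}\ >\ \tfrac1{35}\,.
\]
This event implies $x_i<x_{i+2}<x_{i-1}$, which contradicts \eqref{eq:35} for the pair $(x_{i-1},x_i)$. We conclude that $x_i\parallel x_{i+1}$, $x_i\prec x_{i+2}$ and $x_i\prec x_{i+3}$ for all $i\in\zz$. Thus $P$ is isomorphic to $\mathcal F$. \qed

\section{Final remarks and open problems}\label{s:fin}

\subsection{Sources of the method}
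Average heights, the parameter $\ve$, and the estimates behind \eqref{eq:Fm} and \eqref{eq:rem} without their last terms, go back to Kahn and Saks \cite{KS}. The idea of taking three consecutive elements and separating cases by their relations is due to Brightwell, Felsner and Trotter \cite{BFT}. They study triples with $h(z)-h(x)\le2$, including the two kinds in Section~\ref{s:triples}. We need linear inequalities instead, because ours have to be added up. The triples which are extremal in \cite{BFT} are closed in our terminology. We make no estimate for an individual closed triple, and use Lemma~\ref{l:closed} in its place.

\subsection{Effective inequalities}
The antichain inequality is effective in the sense of \cite{CPP}. After all charges are paid, each placement is left with a nonnegative integer score, which can be computed in polynomial time. Thus the difference of the two sides of \eqref{eq:anti}, multiplied by twice the number of linear extensions, is in $\#\mathrm P$.

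\subsection{Limits of the argument}\label{ss:limits}
We do not expect $2/7$ to be the best constant that this approach can give. However, inequality \eqref{eq:anti} yields a surplus only when $p+p'<\frac8{13}$, and Example~\ref{ex:sharp} shows that its right side cannot be increased. So the present inequalities cannot take the bound past $4/13$. To reach $1/3$, it seems that one needs a potential which is also monotone along parts of the poset of width three. A natural first step is to find the smallest balance constant of a poset as in Theorem~\ref{t:inf}, other than $\mathcal F$.

\end{document}
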